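\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\nm}[1]{\|#1\|}
\renewcommand{\phi}{\varphi}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stokes flows with persistent cusps]{The zero surface tension limit and the existence of 2d Stokes flows with persistent cusps}
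\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional Stokes flow with a free surface, driven by sinks, dipoles or other potential singularities in the fluid. Without surface tension the interface can form a cusp in finite time, and the classical solution ends there. Explicit solutions and formal asymptotics suggest that as the surface tension $\gamma$ tends to zero, the flow converges past this time to a flow with persistent cusps, and that the curvature at the tips is exponentially large in $1/\gamma$. We prove both statements for arbitrary analytic data. We show that the problem with $\gamma=0$ is uniquely solvable in a class of interfaces with $3/2$-cusps, until the interface touches itself, reaches the forcing, or forms a cusp of higher order. During this time the solutions with surface tension remain smooth and converge at the optimal rate $\gamma\log(1/\gamma)$. Their curvature at a persistent cusp obeys the Jeong--Moffatt law $\log\kappa\sim 2\pi U/\gamma$, where $U$ is the speed of the tip relative to the fluid.
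\end{abstract}

\maketitle

\section{Introduction}

A basic problem in the theory of slow viscous flows is to follow the interface between a very viscous, incompressible fluid and a passive gas. Assume that at time $t\ge0$ the fluid occupies a bounded, simply connected region $\Omega(t)$ of the plane, which we identify with $\CC$. Let the viscosity be $1$ and the coefficient of surface tension be $\gamma\ge 0$. The fluid is driven by singularities lying in a compact set $K\subset\Omega(t)$, described by a given function $q(z,t)$ that is holomorphic off $K$. The velocity $v$ and the pressure $p$ satisfy
\begin{equation}\label{stokes}
\begin{cases}
\Delta v=\nabla p,\qquad \dv v=0 &\text{in }\Omega(t)\setminus K,\\
v-\bar q\ \text{ and }\ p\ \text{ extend to a smooth Stokes flow} &\text{in }\Omega(t),\\
(-p\,\mathrm{Id}+\nabla v+\nabla v^{T})\,n=-\gamma\kappa\, n&\text{on }\partial\Omega(t),\\
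\partial\Omega(t)\text{ has normal velocity }v\cdot n,
\end{cases}
\end{equation}
where $n$ is the outward unit normal and $\kappa$ is the curvature, positive for a disc. For instance, $q=-Q/(2z)$ is a sink with flux $\pi Q$, and $q=\alpha/z^2$ is a dipole.

For $\gamma>0$ and no forcing, the local wellposedness of \eqref{stokes} and the stability of the disc are well understood, cf.\ \cite{pr, gp}; see \cite{an} for bubbles and \cite{mp} for graphs in $H^s$, $s>3/2$. These results concern interfaces that are at least $C^1$. A driven viscous interface, however, is observed to sharpen into a cusp that points into the fluid and then stays there \cite{jnrr, jm}. Jeong and Moffatt \cite{jm} found an exact steady flow driven by a dipole, in which the tip is rounded but its curvature is of order
\begin{equation}\label{jm-law}
\exp(2\pi U/\gamma),
\end{equation}
where $U$ is the speed of the fluid past the tip. Eggers \cite{eg} and Brand\~ao, Eggers and Fontelos \cite{bef} have argued, by local asymptotic analysis, that this structure is universal.

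For the initial value problem, Howison and Richardson \cite{hr} solved \eqref{stokes} with a sink for a family of domains whose Riemann maps are binomials. When $\gamma=0$ their solutions break down at a cusp, while for every $\gamma>0$ all of the fluid is removed. Letting $\gamma\to0$ in their formulas gives a ``weak solution'' with persistent cusps. Cummings and Howison \cite{ch} extended the analysis to cubic maps, and exact solutions for bubbles were given in \cite{tv}. To our knowledge, for general data it has remained open whether the solutions with small surface tension survive the formation of a cusp, whether they have a limit, what problem determines this limit, and whether \eqref{jm-law} holds.

In this paper we answer these questions for all analytic initial interfaces and all forcings $q$. We introduce generalized solutions of \eqref{stokes}. When $\gamma=0$ they may have cusps, whose tips move relative to the fluid. We prove that they exist and are unique, that they are the limits of the classical solutions as $\gamma\to0$, and that the classical solutions obey \eqref{jm-law}. The results hold until the limiting interface touches itself or $K$, or forms a cusp of order at least $5/2$; we make no claim beyond that time. For a sink, we exhibit an open set of data for which they hold until the fluid is exhausted.

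The strategy comes from Wu's construction of water waves with angled crests \cite{wu}. There the unknown is the Riemann map, which satisfies a closed system that keeps its meaning when the interface is singular. An a priori estimate that is insensitive to the singularity, together with a blow-up criterion, gives a common lifespan to the solutions with mollified data, and the singular solution is their limit. (A zero surface tension limit for such waves is proved in \cite{ag}.) At an angled crest the derivative of the Riemann map $f$ is infinite, whereas at a cusp it vanishes. The new difficulty is that the coefficient $\gamma/|f'|$ in our equation does not tend to zero with $\gamma$. It concentrates to a measure on the zeros of $f'$, and this measure becomes an unknown of the limiting problem. We show that it acts as a constraint force keeping the zeros out of the unit disc, and we estimate it as in Skorokhod's reflection problem \cite{sk}.

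In Section~\ref{prelim} we derive the equation for the Riemann map, define generalized solutions and prove the a priori estimate. The main results are stated in Section~\ref{main} and proved in Sections~\ref{proof1}--\ref{proof3}. Appendix~\ref{ineq} contains the inequalities and the facts about univalent maps that we use, and Appendix~\ref{iden} some identities.

\section{Preliminaries}\label{prelim}

\subsection{Notation and convention}\label{notation}
The set $K$ is compact and connected, $0\in K$, and $K_d$ is its open $d$-neighborhood. We assume that $q(\cdot,t)$ is holomorphic on $\CC\setminus K$, that $q$ and $\partial_tq$ are continuous on $(\CC\setminus K)\times[0,\infty)$, and that $\lim_{z\to\infty}zq(z,t)$ exists and is real. The last condition says that the forcing exerts no net torque.

$\DD$ is the unit disc and $\TT$ the unit circle; $dA$ and $dm$ are area and arclength on them, normalized to have mass one. The Taylor coefficients of a holomorphic function $\Phi$ on $\DD$ are $\Phi_n$, and
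$$D\Phi:=\zeta\Phi',\qquad L\Phi:=(\zeta\Phi)'=\Phi+D\Phi.$$
For $\rho>1$ let
$$\nm{\Phi}_\rho^2:=\sum_{n\ge0}(n+1)\rho^{2n}|\Phi_n|^2,\qquad |\Phi|_\rho:=\sum_{n\ge0}\rho^{-n}|\Phi_n|,$$
and let $X_\rho$ be the Hilbert space with norm $\nm{\cdot}_\rho$. The embedding $X_R\subset X_\rho$ is compact for $\rho<R$. For $b$ holomorphic on $\DD$, $\cT_b$ is the Toeplitz operator with symbol $\bar b$:
$$(\cT_b\Phi)_n:=\sum_{k\ge0}\bar b_k\Phi_{n+k}.$$
For $\xi\in\TT$ we put
\begin{equation}\label{V}
I_\xi(\zeta):=\frac{\xi+\zeta}{\xi-\zeta},\qquad V_\xi\Phi:=\big(L\Phi-L\Phi(\xi)\big)I_\xi.
\end{equation}

By a \emph{map} we mean a function $f$ that is holomorphic near $\overline\DD$ and univalent on $\DD$, with $f(0)=0$, $f'(0)>0$ and $K\subset f(\DD)$. We always write
$$F:=f/\zeta,\qquad g:=f'=LF.$$
The zeros of $g$ on $\TT$ are simple, by \eqref{koebe}. A map is \emph{regular} if it is injective on $\overline\DD$ and $g\ne0$ on $\TT$.

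\subsection{The equation for the free surface in the Riemann mapping variable}\label{surface-equation}
The formulation below goes back to Hopper \cite{ho} and Richardson \cite{ri}; for the moment form see \cite{chk}, and see also \cite{dg}. We derive it because we need it in both directions.

The solutions of the first two lines of \eqref{stokes} are given by the Goursat formulas
\begin{equation}\label{goursat}
p=-2\Re\phi',\qquad v=\tfrac12\big(\phi-z\overline{\phi'}\big)+\bar\psi+\bar q,
\end{equation}
with $\phi,\psi$ holomorphic on $\Omega(t)$. Let $s$ be the counterclockwise arclength. The traction on $\partial\Omega(t)$ is $-pn+2(\partial_{\bar z}v)\bar n=2i\partial_s(v-\phi)$, and $-\kappa n=i\partial_sn$. So with a unique choice of the free additive constant in $\phi$, the third line of \eqref{stokes} reads
\begin{equation}\label{bc}
v=\phi+\tfrac\gamma2n\qquad\text{on }\partial\Omega(t).
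\end{equation}
The system \eqref{stokes} determines $v$ only up to a rigid motion. Following \cite{hr, ch} we fix the translation by $\phi(0)=0$, and we fix the rotation by $\Im\phi'(0)=0$. \emph{This normalization is part of \eqref{stokes} from now on.}

Let $f(\cdot,t):\DD\to\Omega(t)$ be the Riemann map. Equation \eqref{bc} says that $\psi=\frac12(\bar\phi+\bar z\phi'+\gamma\bar n)-q$ on $\partial\Omega(t)$. Given $\phi$, such a holomorphic $\psi$ exists if and only if the right hand side integrates to zero against $H\,dz$ for all $H=(f^{-1})^k$, $k\ge0$. By Green's formula and $\bar n\,dz=i\,ds$, this condition is
\begin{equation}\label{pressure}
\iint_{\Omega(t)}pH\,dx\,dy=\frac\gamma2\int_{\partial\Omega(t)}H\,ds+i\oint_{\partial\Omega(t)}qH\,dz.
\end{equation}

Since $n=\zeta g/|g|$, the last line of \eqref{stokes} says that $(\partial_tf-\phi\circ f)/(\zeta g)$ has real part $\gamma/(2|g|)$ on $\TT$. By the normalization this function is holomorphic on $\DD$ and real at $0$. Hence
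\begin{equation}\label{kinematic}
\partial_tf=\phi\circ f+\zeta gI,\qquad I:=\int_\TT I_\xi\,d\lambda(\xi),
\end{equation}
where the measure $\lambda=\lambda(t)$ is determined by
\begin{equation}\label{lambda}
|g|\,d\lambda=\tfrac\gamma2\,dm.
\end{equation}
Differentiating \eqref{kinematic} in $\zeta$ gives
\begin{equation}\label{density}
\partial_t|g|^2=-(p\circ f)|g|^2+\dv\big(|g|^2\zeta I\big),
\end{equation}
and the vector field $|g|^2\zeta I$ has normal component $\gamma|g|/2$ on $\TT$. Define power series $S$ and $P=P(f,t)$ by
\begin{equation}\label{SP}
\bar S_k:=\int_\DD\zeta^k|g|^2\,dA,\qquad \bar P_k:=\frac1{\pi i}\oint_\TT\zeta^k q(f(\zeta),t)\,g(\zeta)\,d\zeta.
\end{equation}
Note that $S_0$ and $P_0$ are real. We integrate \eqref{density} against $\zeta^k$ and use \eqref{toeplitz}. This shows that, given \eqref{kinematic}, the condition \eqref{pressure} is equivalent to
\begin{equation}\label{moment}
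\partial_tS+D\cT_IS=P,\qquad S=\cT_gF.
\end{equation}

\subsection{Generalized solutions}\label{general-soln}
The system \eqref{lambda}, \eqref{moment} still makes sense when $\gamma=0$ and $g$ vanishes somewhere on $\TT$. In that case \eqref{lambda} does not force $\lambda=0$. It says only that $\lambda$ is carried by the zeros of $g$.

\begin{definition}\label{def}
A \emph{generalized solution} on $[0,T]$ is a family of maps $f(t)$ together with a measurable family of nonnegative measures $\lambda(t)$ on $\TT$, such that $F:[0,T]\to X_\sigma$ is Lipschitz for some $\sigma>1$, the mass
$$\beta(t):=\lambda(t)(\TT)=I(0,t)$$
is bounded, and \eqref{lambda}, \eqref{moment} hold for almost every $t$. It is \emph{classical} if every $f(t)$ is regular. A solution on a half-open interval is one on each compact subinterval.
\end{definition}

At a simple zero $a$ of $g$ let
\begin{equation}\label{chi}
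\chi(a):=\Re\Big(3+\frac{ag''(a)}{g'(a)}\Big),\qquad \ell_a(\Phi):=-\Re\frac{L\Phi(a)}{ag'(a)}.
\end{equation}
If $a\in\TT$, the interface has a cusp with tip $z_*=f(a)$, and
$$f(ae^{i\theta})-z_*=-\frac{a^2g'(a)}2\Big(\theta^2+\frac i3\Big(3+\frac{ag''(a)}{g'(a)}\Big)\theta^3+O(\theta^4)\Big).$$
So at distance $x$ from the tip, the two branches are $2c_*x^{3/2}+o(x^{3/2})$ apart, where
\begin{equation}\label{cstar}
c_*=\frac{\sqrt2\,\chi(a)}{3|g'(a)|^{1/2}}.
\end{equation}
By Lemma~\ref{lem:cusp}, $\chi(a)\ge0$. If $\chi(a)=0$ the gap is $O(x^{5/2})$, and we call the cusp \emph{degenerate}. A map is \emph{admissible} if it is injective on $\overline\DD$ and has no degenerate cusp. A generalized solution is admissible if every $f(t)$ is.

Given a generalized solution, we define $\phi$ by \eqref{kinematic} and reverse the steps of \S\ref{surface-equation}. A classical solution then gives a solution of \eqref{stokes}. Consider now an admissible solution with $\gamma=0$. The poles of $I$ are canceled by zeros of $g$, so
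\begin{equation}\label{E0}
\phi\circ f=\zeta E,\qquad E:=\partial_tF-gI,
\end{equation}
is holomorphic near $\overline\DD$. The same steps give \eqref{pressure}, and hence a function $\psi$ with $g\cdot(\psi\circ f)$ holomorphic near $\overline\DD$. Thus \eqref{goursat} solves \eqref{stokes} with $\gamma=0$ everywhere except at the tips.

The velocity is continuous at a tip. Indeed, $\Theta:=g\cdot(\bar v-\bar\phi)\circ f$ is smooth near $\TT$ and vanishes on $\TT$, and $\partial_{\bar\zeta}\Theta=-\Re(\bar g\,LE)$ vanishes at $a$. So $\Theta=O(|\zeta-a|^2)$, and $v(z_*)=\phi(z_*)$. By \eqref{kinematic}, the velocity of the tip relative to the fluid is
\begin{equation}\label{tip}
\partial_tf(a)-v(z_*)=-2a^2g'(a)\,\lambda(\{a\}),
\end{equation}
which points into the gap. Finally $p\circ f=-2\Re(LE/g)$, so the pressure ahead of the tip has an inverse square root singularity with coefficient
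\begin{equation}\label{pstar}
p_*:=\lim_{r\uparrow1}|f(ra)-z_*|^{1/2}\,p(f(ra))=-(2|g'(a)|)^{1/2}\,\ell_a(E).
\end{equation}

\subsection{An a priori estimate}\label{a priori}
Let $f$ be a map with $K_d\subset f(\DD)$. By the Schwarz lemma $g(0)\ge d$. Since $K_d$ is connected, Montel's theorem gives $r_d<1$, depending only on $K$ and $d$, such that $|f^{-1}|\le r_d$ on $K_{d/2}$. Write $\bar P_k$ as the integral of $(f^{-1})^kq/(\pi i)$ over a fixed cycle in $K_{d/2}\setminus K$. For $t\le T$ we get
\begin{equation}\label{Pbound}
|P_k|\le C(K,q,d,T)\,r_d^k.
\end{equation}

For $1<R<1/r_d$ and $M>0$, let
$$\cK=\cK(R,M,d):=\{\text{maps } f:\ K_d\subset f(\DD),\ \nm F_R\le M\},\qquad\rho:=\sqrt R.$$
We give $\cK$ the metric $\nm{F-\tilde F}_\rho$. It is compact, by the theorems of Hurwitz and Carath\'eodory, and all the norms $\nm\cdot_{\sigma}$ with $1<\sigma<R$ define the same topology on it. Moving the contour in \eqref{SP} to a circle of radius between $r_d$ and $1/R$ shows that
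\begin{equation}\label{Plip}
\nm{P(f,t)-P(\tilde f,s)}_R\le C\big(\nm{F-\tilde F}_\rho+|t-s|\big),\qquad f,\tilde f\in\cK,\quad t,s\le T.
\end{equation}

The following estimate uses nothing about $\lambda$ except its sign. It is therefore uniform in $\gamma$ and unaffected by cusps. Analytic a priori estimates for capillary flow were used earlier in \cite{an, pr}. We write $B(t):=\int_0^t\beta(s)\,ds$.

\begin{proposition}\label{prop:a priori}
Let $f$ be a generalized solution on $[0,T']$, $T'\le T$, with any $\gamma\ge0$. Assume that $\nm{F(0)}_{R_0}\le M_0$ for some $R_0>1$, and that $K_d\subset\Omega(t)$ for all $t$. Then, with $\sigma_0:=\max(r_d,1/R_0)$,
\begin{equation}\label{Fn}
|F_n(t)|\le Cn^2\sigma_0^n\Big(e^{-B(t)}+\int_0^te^{B(s)-B(t)}\,ds\Big),\qquad n\ge1,
\end{equation}
and $f(t)\in\cK(R,M,d)$. The constants $C,R,M$ depend only on $K,q,d,T,R_0,M_0$.
\end{proposition}

\begin{proof}
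Fix $t$. For $s\le t$, let $w(\zeta,s)$ be the position at time $t$ of the trajectory of $\dot\zeta=-\zeta I$ that is at $\zeta$ at time $s$. Since $\Re I\ge0$ this is a L\"owner flow \cite[Ch.~6]{po}: $w(\cdot,s)$ is a holomorphic self-map of $\DD$, $w(0,s)=0$, $w'(0,s)=e^{B(s)-B(t)}$, and $\partial_sw=\zeta I\partial_\zeta w$. By Harnack's inequality, along a trajectory
$$\frac d{ds}\log\frac{|\zeta|}{(1-|\zeta|)^2}=-\frac{1+|\zeta|}{1-|\zeta|}\Re I\le-\beta.$$
Hence $|w(\zeta,s)|\le e^{B(s)-B(t)}(1-|\zeta|)^{-2}$. Let $n\ge1$ and $h:=w^n$. Then $h_k=0$ for $k<n$, and Cauchy's estimate on $|\zeta|=k/(k+1)$ gives
\begin{equation}\label{hk}
|h_k(s)|\le e\,(k+1)^2e^{B(s)-B(t)}.
\end{equation}
We have $\partial_sh_k=\sum_{j\le k}jh_jI_{k-j}$, while \eqref{moment} reads $\partial_s\bar S_j=\bar P_j-j\sum_{l}I_l\bar S_{j+l}$. So $\partial_s\sum h_k\bar S_k=\sum h_k\bar P_k$; the series converge absolutely because $|I_l|\le2\beta$. Therefore
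\begin{equation}\label{duhamel}
\bar S_n(t)=\sum_{k\ge n}h_k(0)\bar S_k(0)+\int_0^t\sum_{k\ge n}h_k(s)\bar P_k(s)\,ds.
\end{equation}
By \eqref{T1} and \eqref{Pbound}, $|S_k(0)|+|P_k(s)|\le C\sigma_0^k$. So \eqref{fn-S} below follows from \eqref{hk} and \eqref{duhamel}:
\begin{equation}\label{fn-S}
|S_n(t)|\le Cn^2\sigma_0^n\Big(e^{-B(t)}+\int_0^te^{B(s)-B(t)}\,ds\Big).
\end{equation}
Now $F=\cT_{1/g}S$, and $|(1/g)_k|\le 8e(k+1)/d$ by \eqref{koebe2}. This gives \eqref{Fn}. Finally $F_0^2\le S_0$ and $\partial_tS_0=P_0$, so $\nm{F(t)}_R$ is bounded for any $R<1/\sigma_0$.
\end{proof}

\subsection{The quasilinear form of the equation}
From now on constants may depend on $K$, $q$, $\cK$, $T$ and an upper bound for $\gamma$. The derivative of $F\mapsto S$ is the real linear operator
\begin{equation}\label{A}
A_f\Phi:=\cT_g\Phi+\cT_{L\Phi}F.
\end{equation}
Lemma~\ref{lem:inv} shows that it does not degenerate when cusps form. Let
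$$N:=\int_\TT g(\xi)I_\xi\,d\lambda(\xi).$$
By \eqref{lambda}, $|N_k|\le\gamma$ for all $k$.

\begin{lemma}\label{lem:quasi}
A generalized solution with values in $\cK$ satisfies, for almost every $t$,
\begin{equation}\label{quasi}
\partial_tF=\int_\TT V_\xi F\,d\lambda(\xi)+E,\qquad\nm E_R\le C.
\end{equation}
In particular $\nm{\partial_tF}_\sigma\le C_\sigma(1+\beta)$ for $1<\sigma<R$. For two such solutions, possibly with different surface tensions, and almost all $t,s$,
\begin{equation}\label{Elip}
\nm{E(t)-\tilde E(s)}_\rho\le C\Big(\nm{F(t)-\tilde F(s)}_\rho+|t-s|+\sup_k|N_k(t)-\tilde N_k(s)|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $W:=\int V_\xi F\,d\lambda=gI-N$ and $E:=\partial_tF-W$. Equation \eqref{moment} says $A_f\partial_tF=P-D\cT_IS$. Subtracting \eqref{AW} gives
\begin{equation}\label{Eeq}
A_fE=P-g(0)N_0+\cT_{LN}F,\qquad\Im E_0=\Im N_0.
\end{equation}
The right hand side of the first equation is bounded in $X_R$, by \eqref{Pbound} and \eqref{T1}. So $\nm E_R\le C$ by Lemma~\ref{lem:inv}. Next,
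$$A_f(E-\tilde E)=(A_fE-A_{\tilde f}\tilde E)-\cT_{g-\tilde g}\tilde E-\cT_{L\tilde E}(F-\tilde F),$$
and \eqref{Elip} follows from \eqref{Eeq}, \eqref{Plip}, \eqref{T1} and Lemma~\ref{lem:inv}.
\end{proof}

When $\gamma=0$ we have $N=0$, so $E$ is the function in \eqref{E0}. By \eqref{Elip} it agrees almost everywhere with a Lipschitz function of $t$. We use this representative, so that $v$, $p$ and $p_*$ are defined at all times. For a classical solution, $\lambda$ and $N$ are continuous in $t$, and \eqref{quasi}, \eqref{Elip} show that $F$ is $C^1$ in $t$.

\subsection{Local wellposedness with surface tension}

\begin{proposition}\label{prop:local}
Let $\gamma>0$. For every regular initial map there is a classical solution on some interval $[0,\tau]$, $\tau>0$. Classical solutions are determined by their initial data.
\end{proposition}

\begin{proof}
Let $\Pi_n$ be the real vector space of polynomials of degree $\le n$ with real constant term. If $f$ is regular and $F\in\Pi_n$, then $A_f$ maps $\Pi_n$ to itself, bijectively by Lemma~\ref{lem:inv}. Replace $P$ and the initial $F$ by their Taylor polynomials of degree $n$. Then \eqref{lambda}, \eqref{moment} become an ODE in $\Pi_n$.

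Take a closed ball in $C^1(\overline\DD)$ around the initial map, so small that its members are injective and satisfy $|g|\ge c>0$ and $K_d\subset f(\DD)$. While the solution of the ODE is in this ball, $\beta\le C$. The proofs of Proposition~\ref{prop:a priori} and of \eqref{quasi} use only the bound \eqref{Pbound} on $P$. So the solution lies in a fixed $\cK$ and $\nm{\partial_tF}_\rho\le C$. Hence for large $n$ it stays in the ball for a time $\tau$ independent of $n$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C([0,\tau],X_\rho)$, and the limit is a classical solution.

Two classical solutions on a compact interval lie in a common $\cK$, and $|g|,|\tilde g|\ge c>0$ on $\TT$. So the total variation of $\lambda-\tilde\lambda$ and $\sup_k|N_k-\tilde N_k|$ are $O(\nm{F-\tilde F}_\rho)$. By Lemma~\ref{lem:quasi},
$$\partial_t(F-\tilde F)=\int V_\xi(F-\tilde F)\,d\lambda+O(\nm{F-\tilde F}_\rho)\qquad\text{in }X_\rho.$$
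Uniqueness follows from \eqref{dissip} and Gronwall's inequality.
\end{proof}

\section{The main results}\label{main}

Our first result is the wellposedness of \eqref{stokes}, without surface tension, in a regime that includes cusps. The initial interface may be smooth or may already have cusps, and the number of cusps may change in time.

\begin{theorem}[Flows with persistent cusps]\label{th:exist}
Let $f^\ini$ be an admissible map and let $\gamma=0$.

1. There is a unique admissible generalized solution $(f^0,\lambda^0)$ with $f^0(0)=f^\ini$, defined on a maximal interval $[0,T_0)$, $T_0>0$.

2. If $T_0<\infty$, then either $\liminf_{t\to T_0}\dist(K,\partial\Omega(t))=0$, or $f^0(t)$ converges as $t\to T_0$, uniformly near $\overline\DD$, to a map whose boundary curve has a double point or a degenerate cusp.

3. For almost every $t$, each cusp has $p_*\ge0$, and its tip moves relative to the fluid with speed
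\begin{equation}\label{U}
U:=\frac{2p_*}{3c_*}.
\end{equation}
A cusp with $p_*>0$ persists as long as $p_*$ remains positive.
\end{theorem}

\subsection{The data for the problem with surface tension}\label{id}
If $f^\ini$ is regular we let $f^{\ini,\gamma}:=f^\ini$. Otherwise we mollify by the Poisson kernel, as in \cite{wu}, and let
$$f^{\ini,\gamma}(\zeta):=f^\ini(e^{-\gamma}\zeta),$$
which is a regular map for small $\gamma>0$. Let $f^\gamma$ be the maximal classical solution with surface tension $\gamma$ and initial map $f^{\ini,\gamma}$.

\begin{theorem}[The zero surface tension limit]\label{th:limit}
Let $T<T_0$ and $\epsilon(\gamma):=\gamma\log(1/\gamma)$. There are $\rho>1$ and $C$ such that the following hold for all sufficiently small $\gamma>0$.

1. The classical solution $f^\gamma$ exists on $[0,T]$, its curvature is bounded by $e^{C/\gamma}$, and
\begin{equation}\label{rate}
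\sup_{[0,T]}\nm{F^\gamma(t)-F^0(t)}_\rho\le C\epsilon(\gamma).
\end{equation}

2. Let $a(t)\in\TT$, $t\in[t_1,t_2]\subset[0,T]$, be a continuous family of zeros of $g^0(t)$ with $U(t)>0$. Let $\kappa^\gamma(t)$ be the maximum of $|\kappa|$ over the image under $f^\gamma(t)$ of an arc of $\TT$ centered at $a(t)$, of sufficiently small fixed length. Then for each $\tau>0$, as $\gamma\to0$,
\begin{equation}\label{law}
\log\kappa^\gamma(t)=\frac{2\pi U(t)}\gamma+O\Big(\frac{\epsilon(\gamma)}\gamma\Big)\qquad\text{uniformly on }[t_1+\tau,t_2].
\end{equation}

3. Let $\omega(t)$ be the smallest of the following numbers: $1/2$, the speeds $U$ of the cusps of $f^0(t)$, and the distances to $\TT$ of the zeros of $g^0(t)$ in $1<|\zeta|<\rho$. If
\begin{equation}\label{nd}
\int_0^T\log\frac1{\omega(t)}\,dt<\infty,
\end{equation}
then \eqref{rate} and \eqref{law} hold with $\epsilon(\gamma)=\gamma$. In this case $\kappa^\gamma(t)e^{-2\pi U(t)/\gamma}$ stays between two positive constants on $[t_1+\tau,t_2]$.
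\end{theorem}

\begin{remark}
1. Condition \eqref{nd} holds, for example, if every cusp has $p_*>0$ from its first appearance up to time $T$. Indeed by \eqref{delta} the zeros of $g^0$ then reach $\TT$ with nonzero speed.

2. Without \eqref{nd} the rate in \eqref{rate} cannot be improved. Let $q=0$ and let $f^\ini$ have a cusp, so that $f^0\equiv f^\ini$. Let $a^\gamma$ be the nearby zero of $g^\gamma$ and $\delta=\log|a^\gamma|$. Then $\delta\le C\nm{F^\gamma-F^0}_\rho\le C\gamma\log(1/\gamma)$, and $E^\gamma=O(\gamma)$ by \eqref{Elip}. So \eqref{delta} and \eqref{betaj} give $\dot\delta\ge c\gamma\log(1/\gamma)$.
\end{remark}

Our last result extends the complete extraction found in \cite{hr} from explicit solutions to an open set of data.

\begin{theorem}[Complete extraction by a sink]\label{th:sink}
Let $K=\{0\}$ and $q=-Q/(2z)$ with a constant $Q>0$. For each $R_0>1$ there is $\eta_0>0$ with the following property. Let $f^\ini$ be regular, with
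\begin{equation}\label{near}
\nm{F^\ini-F^\ini_0-F^\ini_1\zeta}_{R_0}<\eta_0|F_1^\ini|,
\end{equation}
and let $T_e:=|\Omega(0)|/(\pi Q)$ be the time needed to remove all of the fluid. Then $T_0=T_e$, and for every $\gamma>0$ the classical solution exists on $[0,T_e)$. Moreover $f^0$ has a cusp with $U>0$ at times arbitrarily close to $T_e$.
\end{theorem}

\section{The proof of Theorem~\ref{th:exist}}\label{proof1}

We construct $f^0$ as a limit of the solutions $f^\gamma$. The main points are a bound for $\beta$ that is uniform in $\gamma$ (\S\ref{ubound}) and a stability estimate (\S\ref{stability}).

\subsection{The motion of the zeros}\label{zeros}
Let $f_*\in\cK$ be admissible, and let $\xi_1,\dots,\xi_l$ be the zeros of $g_*$ on $\TT$; possibly $l=0$. Take small disjoint closed discs $\cD_j\subset\{|\zeta|<\rho\}$ centered at $\xi_j$, and let $J_j:=\cD_j\cap\TT$. For $f$ in a small open neighborhood of $f_*$ in $\cK$, the function $g$ has exactly one zero $a_j$ in $\cD_j$. This zero lies in the concentric disc of half the radius and is a Lipschitz function of $F\in X_\rho$. Moreover
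\begin{equation}\label{chart}
c\le\frac{|g(\zeta)|}{|\zeta-a_j|}\le C\ \text{ on }\cD_j,\qquad |g|\ge c\ \text{ on }\TT\setminus\bigcup_jJ_j,\qquad\chi(a_j)\ge c>0.
\end{equation}
We call such a neighborhood a \emph{chart} centered at $f_*$. In a chart we write
$$\delta_j:=\log|a_j|\in[0,\tfrac12],\qquad e_j:=a_j/|a_j|,\qquad\beta_j:=\lambda(J_j),\qquad y_j:=\ell_{a_j}(E).$$

\begin{lemma}\label{lem:zeros}
While a generalized solution is in a chart, we have for almost every $t$
\begin{align}
\partial_tF&=\sum_j\beta_jV_{e_j}F+E+O(\gamma)\ \text{ in }X_\rho,\qquad\beta=\sum_j\beta_j+O(\gamma),\label{reduced}\\
\dot\delta_j&=\chi(a_j)\beta_j+y_j+\varrho_j+O(\gamma),\qquad 0\le\varrho_j\le C\delta_j\beta.\label{delta}
\end{align}
If $\gamma=0$, then $\beta_j\delta_j=0$. If $\gamma>0$ and the solution is classical, then
\begin{equation}\label{betaj}
\beta_j=\frac{\gamma}{2\pi|g'(a_j)|}\log\frac1{\delta_j}+O(\gamma).
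\end{equation}
In this case $|\kappa|\le C$ off the arcs $f(J_j)$, $|\kappa|\le C\delta_j^{-2}$ on $f(J_j)$, and $|\kappa|\ge c\,\delta_j^{-2}$ at $f(e_j)$ when $\delta_j$ is small.
\end{lemma}

\begin{proof}
By \eqref{lambda} and \eqref{chart},
\begin{equation}\label{conc}
\lambda\Big(\TT\setminus\bigcup_jJ_j\Big)+\sum_j\int_{J_j}|\xi-a_j|\,d\lambda(\xi)\le C\int_\TT|g|\,d\lambda\le C\gamma.
\end{equation}
Since $|\xi-e_j|\le2|\xi-a_j|$ and $\xi\mapsto V_\xi F\in X_\rho$ is Lipschitz, \eqref{reduced} follows from \eqref{quasi}. For $\gamma=0$, \eqref{conc} also gives $\beta_j\delta_j=0$.

Differentiating $g(a_j(t),t)=0$ gives $\dot\delta_j=\ell_{a_j}(\partial_tF)$. We insert \eqref{quasi}, and use \eqref{near-id} on $J_j$ and \eqref{far-id} off $J_j$. By \eqref{conc} this gives \eqref{delta}, with
$$\varrho_j=\int_{\TT\setminus J_j}\frac{|a_j|^2-1}{|\xi-a_j|^2}\,d\lambda(\xi).$$

On $J_j$ we have $|g(\xi)|^{-1}=|g'(a_j)|^{-1}|\xi-a_j|^{-1}+O(1)$. Also
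$$\int_{J_j}|\xi-a_j|^{-1}\,dm=\pi^{-1}\log(1/\delta_j)+O(1).$$
This proves \eqref{betaj}. The curvature bounds follow from $\kappa=|g|^{-1}\Re(1+\xi g'/g)$, because $\xi g'/g=\xi/(\xi-a_j)+O(1)$ on $J_j$ and $e_j/(e_j-a_j)=-(|a_j|-1)^{-1}$.
\end{proof}

\subsection{Uniformly bounded quantities}\label{ubound}

\begin{proposition}\label{prop:ubound}
Let $\cC\subset\cK$ be a compact set of admissible maps, and let $C_0,\gamma_1,T>0$. There is $C_1$ with the following property. Let $f$ be a classical solution on $[0,T')$, $T'\le T$, with $0<\gamma\le\gamma_1$ and values in $\cC$. Assume that initially all zeros $a$ of $g$ in $|\zeta|<\rho$ satisfy $\log|a|>e^{-C_0/\gamma}$. Then at all times they satisfy $\log|a|>e^{-C_1/\gamma}$. Moreover
$$\beta+\nm{\partial_tF}_\rho\le C,\qquad|\kappa|\le Ce^{2C_1/\gamma},$$
with $C$ independent of $\gamma$ and $T'$, and $f$ extends as a classical solution beyond $T'$.
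\end{proposition}

\begin{proof}
Cover $\cC$ by finitely many charts. In each of them $|y_j|\le C$ by \eqref{quasi}. So by \eqref{chart}, \eqref{delta} and \eqref{betaj},
\begin{equation}\label{repel}
\dot\delta_j\ge c\,\gamma\log(1/\delta_j)-C.
\end{equation}
This holds for all $t$, since the solution is $C^1$ in time. Choose $C_1>\max(C_0,C/c)$ so large that, in each chart, any zero with $\log|a|\le e^{-C_1/\gamma_1}$ is one of the $a_j$. Suppose that there is a first time at which some zero has $\log|a|=e^{-C_1/\gamma}$. At that time $\dot\delta_j\le0$ for this zero, while \eqref{repel} gives $\dot\delta_j\ge cC_1-C>0$. So there is no such time.

The stated bounds now follow from Lemmas~\ref{lem:zeros} and~\ref{lem:quasi}. As $t\to T'$, $f(t)$ converges to an element of $\cC$ whose derivative has no zero on $\TT$. This is a regular map, so Proposition~\ref{prop:local} continues the solution.
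\end{proof}

The data of \S\ref{id} satisfy the hypothesis on the zeros with $C_0$ independent of $\gamma$. In the mollified case this is because $\log|a|\ge\gamma>e^{-1/\gamma}$.

\subsection{A stability estimate}\label{stability}
The masses $\beta_j$ are not continuous functions of $f$ when $\gamma=0$, so we cannot estimate their differences pointwise. We estimate the time integrals of the differences instead. We put $\epsilon(0):=0$.

\begin{proposition}\label{prop:stab}
Let $\tilde f$ be an admissible generalized solution on $[0,T]$ with zero surface tension and values in $\cK$, and let $b>0$. There are $\eta>0$ and $C$ with the following property. Let $f$ be a generalized solution on $[0,T']$, $T'\le T$, with values in $\cK$ and surface tension $0\le\gamma\le1/e$, classical if $\gamma>0$. If $\beta\le b$ and $\nm{F-\tilde F}_\rho\le\eta$ on $[0,T']$, then
\begin{equation}\label{stab}
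\sup_{[0,T']}\nm{F-\tilde F}_\rho\le C\big(\nm{F(0)-\tilde F(0)}_\rho+\epsilon(\gamma)\big).
\end{equation}
Here $\epsilon(\gamma)=\gamma\log(1/\gamma)$ in general, and $\epsilon(\gamma)=\gamma$ if $\tilde f$ satisfies \eqref{nd}.
\end{proposition}

\begin{proof}
To each point $f_*$ of the compact curve $\tilde f([0,T])$ we attach a chart, whose size is fixed in Step~2. If $\eta$ is small, $[0,T]$ splits into finitely many intervals, independent of $f$, on each of which $f$ and $\tilde f$ lie in a single one of these charts. It suffices to prove \eqref{stab} on one such interval, with its left endpoint $t_0$ as the initial time. Let
$$\Lambda_j(t):=\int_{t_0}^t(\beta_j-\tilde\beta_j)\,ds,\qquad\tilde V_j:=V_{\tilde e_j}\tilde F,\qquad Z:=F-\tilde F-\sum_j\Lambda_j\tilde V_j,$$
and
$$Z^*(t):=\sup_{[t_0,t]}\nm Z_\rho,\qquad\Lambda^*(t):=\sup_{[t_0,t]}\max_j|\Lambda_j|.$$

\subsubsection*{Step 1. Controlling $Z$}
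By Lemma~\ref{lem:quasi}, $\tilde V_j$ is bounded and Lipschitz in time, with values in $X_\sigma$ for each $\sigma<R$. In particular $\nm{F-\tilde F}_\rho\le Z^*+C\Lambda^*$. We subtract the equations \eqref{reduced} for $F$ and $\tilde F$. The terms containing $\beta_j-\tilde\beta_j$ cancel, and
$$\partial_tZ=\sum_j\beta_j\big(V_{e_j}F-\tilde V_j\big)+(E-\tilde E)-\sum_j\Lambda_j\partial_t\tilde V_j+O(\gamma).$$
Here
$$V_{e_j}F-\tilde V_j=V_{e_j}Z+\sum_i\Lambda_iV_{e_j}\tilde V_i+(V_{e_j}-V_{\tilde e_j})\tilde F.$$
We have $|e_j-\tilde e_j|\le C\nm{F-\tilde F}_\rho$, and $\nm{E-\tilde E}_\rho\le C(\nm{F-\tilde F}_\rho+\gamma)$ by \eqref{Elip}. Hence
$$\partial_tZ=\sum_j\beta_jV_{e_j}Z+O(Z^*+\Lambda^*+\gamma)\qquad\text{in }X_\rho.$$
The first term loses a derivative, but $0\le\beta_j\le b$ and \eqref{dissip} applies. Therefore
\begin{equation}\label{Z}
Z^*(t)\le\nm{F(t_0)-\tilde F(t_0)}_\rho+C\int_{t_0}^t(Z^*+\Lambda^*+\gamma)\,ds.
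\end{equation}

\subsubsection*{Step 2. Comparing the zeros}
Let $\chi_j>0$ and $\ell_j$ be the quantities \eqref{chi} for $f_*$ at $\xi_j$. By the implicit function theorem, $\delta_j$ is a $C^1$ function of $F\in X_\rho$ near $F_*$, with differential $\ell_j$ at $F_*$. By \eqref{near-id} and \eqref{far-id}, $\ell_j(V_{\xi_i}F_*)$ equals $\chi_j$ if $i=j$ and $0$ otherwise. Also $\tilde V_i\to V_{\xi_i}F_*$ in $X_\rho$ as $\tilde f\to f_*$ in $\cK$. We apply the mean value theorem to $\delta_j$ and insert $F-\tilde F=Z+\sum\Lambda_i\tilde V_i$. If the chart is small enough, we get
\begin{equation}\label{compare}
|\delta_j-\tilde\delta_j-\chi_j\Lambda_j|\le\chi_j\mu\quad\text{on }[t_0,t],\qquad\mu:=CZ^*(t)+\tfrac12\Lambda^*(t).
\end{equation}

\subsubsection*{Step 3. Controlling $\Lambda_j$}
Fix $t$ and work on $[t_0,t]$. Wherever $\Lambda_j<-\mu$, \eqref{compare} gives $\tilde\delta_j>\delta_j\ge0$. There $\tilde\beta_j=0$, and so $\dot\Lambda_j\ge0$. Since $\Lambda_j(t_0)=0$, it follows that $\Lambda_j\ge-\mu$.

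Wherever $\Lambda_j>\mu+\gamma/\chi_j$, \eqref{compare} gives $\delta_j>\tilde\delta_j+\gamma$. If $\gamma=0$, then $\beta_j=0$ and $\dot\Lambda_j\le0$ there. If $\gamma>0$, then \eqref{betaj} gives there
$$\dot\Lambda_j\le\nu_j:=\Big(C\gamma\log\frac1{\tilde\delta_j+\gamma}-\tilde\beta_j\Big)_+\le C\gamma\log\frac1\gamma.$$
We also have $\nu_j\le C\gamma\log(1/\omega)$ almost everywhere, where $\omega$ is the function in \eqref{nd} for $\tilde f$. This is clear where $\tilde\delta_j>0$, since then $\tilde\delta_j\ge c\omega$. Almost everywhere on the set where $\tilde\delta_j=0$, the derivative of $\tilde\delta_j$ vanishes. So by \eqref{delta}, \eqref{cstar}, \eqref{pstar} and \eqref{U},
\begin{equation}\label{balance}
\tilde\beta_j=-\frac{\tilde y_j}{\chi(\tilde a_j)}=\frac{U}{2|\tilde g'(\tilde a_j)|}\qquad\text{a.e. on }\{\tilde\delta_j=0\}.
\end{equation}
On this set $\tilde\beta_j\ge c\omega$. Thus $\nu_j>0$ forces $\omega\le C\sqrt\gamma$, and hence $\log(1/\gamma)\le C\log(1/\omega)$. This proves the second bound for $\nu_j$.

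In all cases we obtain $\Lambda_j\le\mu+C\epsilon(\gamma)$. Together with the lower bound and the definition of $\mu$, this gives
$$\Lambda^*(t)\le CZ^*(t)+C\epsilon(\gamma).$$
Inserting this in \eqref{Z} and applying Gronwall's inequality proves \eqref{stab}.
\end{proof}

\subsection{Passing to the limit}\label{limit}
Choose $d$ with $K_{2d}\subset f^\ini(\DD)$. The functions $F^{\ini,\gamma}$ are bounded in some $X_{R_0}$. Let $\cK$ be given by Proposition~\ref{prop:a priori} for these data, this $d$, and $T=1$. Then $f^\ini\in\cK$ and $\nm{F^{\ini,\gamma}-F^\ini}_\rho\le C\gamma$. Let
$$\cC:=\{f\in\cK:\nm{F-F^\ini}_\rho\le\eta\}.$$
For small $\eta$, every $f\in\cC$ is admissible by Lemma~\ref{lem:cusp}, and satisfies $K_{3d/2}\subset f(\DD)$ by Rouch\'e's theorem. So by Proposition~\ref{prop:a priori}, $f^\gamma$ can leave $\cC$ only by reaching distance $\eta$ from $f^\ini$. Until then, Proposition~\ref{prop:ubound} shows that it remains classical, with $\beta^\gamma+\nm{\partial_tF^\gamma}_\rho\le C$. Hence there is $\tau>0$ such that, for all small $\gamma$, $f^\gamma$ exists and lies in $\cC$ on $[0,\tau]$.

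Along a sequence $\gamma\to0$, $F^\gamma$ converges in $C([0,\tau],X_\rho)$ to a Lipschitz function $F^0$, with $f^0(t)\in\cC$. We may also assume that the measures $\lambda^\gamma(t)\,dt$ converge weakly on $\TT\times[0,\tau]$. Since $\beta^\gamma\le C$, the limit has the form $\lambda^0(t)\,dt$ with $\beta^0\le C$. The coefficients $I^\gamma_k$ are uniformly bounded and converge weakly in time, while $S^\gamma$ and $P(f^\gamma,t)$ converge uniformly in $X_\rho$. So \eqref{moment} passes to the limit. Finally
$$\int_0^\tau\!\!\int_\TT|g^0|\,d\lambda^0\,dt=\lim\int_0^\tau\!\!\int_\TT|g^\gamma|\,d\lambda^\gamma\,dt=\lim\frac{\gamma\tau}2=0,$$
which is \eqref{lambda} with $\gamma=0$. Thus $(f^0,\lambda^0)$ is an admissible generalized solution.

\subsection{Completing the proof of Theorem~\ref{th:exist}}

\subsubsection*{Step 1. Uniqueness}
Two admissible solutions on a compact interval lie in a common $\cK$, by Proposition~\ref{prop:a priori}. If they agree at some time, Proposition~\ref{prop:stab} with $\gamma=0$ shows that they agree a little longer. So the maps are unique, and \eqref{balance} determines the measures for almost every $t$. With \S\ref{limit}, this proves part~1.

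\subsubsection*{Step 2. The motion of the tips}
The first statement of part~3 follows from \eqref{balance} and \eqref{tip}. Suppose that $\delta_j=0$ and $p_*>0$ at some time. Then $y_j<0$ at that time, and by continuity a little later. Where $\delta_j>0$ we have $\beta_j=0$, so $\dot\delta_j\le C\delta_j$ by \eqref{delta}. Hence $\delta_j$ remains zero while $y_j<0$, and the cusp persists.

\subsubsection*{Step 3. The blow-up criterion}
Assume that $T_0<\infty$ and that $K_d\subset\Omega(t)$ on $[0,T_0)$ for some $d>0$. By Proposition~\ref{prop:a priori}, $f^0$ stays in some $\cK$. Suppose that $B(t)\to\infty$ as $t\to T_0$. Then the last factor in \eqref{Fn} tends to zero, by dominated convergence. Since $g^0(0,t)\ge d$, the function $g^0$ then has no zero on $\TT$ for $t$ near $T_0$. So $\beta=0$ near $T_0$, a contradiction.

Thus $\beta$ is integrable, and by Lemma~\ref{lem:quasi}, $f^0(t)$ converges to some $f_*\in\cK$. Suppose that $f_*$ is admissible. Then \eqref{balance}, in a chart centered at $f_*$, shows that $\beta$ is bounded up to $T_0$, and \S\ref{limit} continues the solution from $f_*$. This contradicts the maximality of $T_0$. So $f_*$ is not admissible, which is part~2. \qed

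\section{The proof of Theorem~\ref{th:limit}}\label{proof2}

We prove parts 1 and 2 with $\epsilon=\epsilon(\gamma)$ as in Proposition~\ref{prop:stab}. This proves part~3 at the same time.

\subsection{The convergence}
Choose $d$ with $K_{2d}\subset f^0(\DD,t)$ on $[0,T]$. Let $\cK$ be given by Proposition~\ref{prop:a priori} for this $d$ and $T$, and for the data $f^\ini$ and $f^{\ini,\gamma}$. Let $\cC$ be the closed $\eta_1$-neighborhood of $f^0([0,T])$ in $\cK$. As in \S\ref{limit}, for small $\eta_1$ its elements are admissible and satisfy $K_{3d/2}\subset f(\DD)$. Let $b$ be the bound for $\beta$ given by Proposition~\ref{prop:ubound}, and let $\eta\le\eta_1$ be given by Proposition~\ref{prop:stab}.

As long as $\nm{F^\gamma-F^0}_\rho\le\eta$, the solution $f^\gamma$ lies in $\cC$, remains classical and has $\beta^\gamma\le b$. During this time \eqref{stab} gives $\nm{F^\gamma-F^0}_\rho\le C\epsilon$, which is less than $\eta/2$ for small $\gamma$. By continuity $f^\gamma$ exists on $[0,T]$ and satisfies \eqref{rate}. The curvature bound is that of Proposition~\ref{prop:ubound}.

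\subsection{The curvature at the tip}
Let $a^\gamma(t)$ be the zero of $g^\gamma(t)$ near $a(t)$, and put
$$\delta:=\log|a^\gamma|,\qquad u:=\frac\gamma\pi\log\frac1\delta,\qquad\theta(t):=\frac{\chi(a(t))}{2|(g^0)'(a(t),t)|}.$$
On $[t_1,t_2]$ we have $\theta\ge\theta_0>0$, and $U$ is Lipschitz with $U\ge U_0>0$. By \eqref{rate} and \eqref{Elip},
$$\delta+|a^\gamma-a|+\nm{E^\gamma-E^0}_\rho\le C\epsilon.$$
By Proposition~\ref{prop:ubound}, $u+\beta^\gamma\le C$. Also $\ell_a(E^0)=-\theta U$, by \eqref{cstar}, \eqref{pstar} and \eqref{U}. So \eqref{delta} and \eqref{betaj}, applied in finitely many charts, give
\begin{equation}\label{ode}
|\dot\delta-\theta\,(u-U)|\le C\epsilon\qquad\text{on }[t_1,t_2].
\end{equation}

For a large constant $\Gamma$ we use the barriers
$$\delta_\pm(t):=\exp\Big(-\frac\pi\gamma\big(U(t)\mp\Gamma\epsilon\big)\Big).$$
Since $U\ge U_0$, we have $\delta_\pm+|\dot\delta_\pm|\le\epsilon$ once $\gamma$ is small, depending on $\Gamma$. Where $\delta>\delta_+$ we have $u<U-\Gamma\epsilon$, and where $\delta<\delta_-$ we have $u>U+\Gamma\epsilon$. So by \eqref{ode}, each of the functions $\delta-\delta_+$ and $\delta_--\delta$ decreases at rate at least $(\theta_0\Gamma-C)\epsilon$ wherever it is positive. Both are at most $C\epsilon$ at time $t_1$. Here $C$ does not depend on $\Gamma$.

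Choose $\Gamma$ with $(\theta_0\Gamma-C)\tau>C$. Then $\delta_-\le\delta\le\delta_+$ on $[t_1+\tau,t_2]$, that is, $|u-U|\le\Gamma\epsilon$. By Lemma~\ref{lem:zeros},
$$\log\kappa^\gamma=2\log\frac1\delta+O(1)=\frac{2\pi u}\gamma+O(1),$$
and \eqref{law} follows. \qed

\section{The proof of Theorem~\ref{th:sink}}\label{proof3}

Here $P=-Q$, so $S_0(t)=Q(T_e-t)$. Consider any generalized solution with initial map $f^\ini$ and any $\gamma\ge0$. The constants in Step~1 depend only on $R_0$.

\subsubsection*{Step 1. The first mode remains dominant}
We say that $\Phi$ has property $(\eta,R)$ if $\Phi_1\ne0$ and $|\Phi_n|\le\eta R^{-n}|\Phi_1|$ for $n\ge2$. Suppose that this holds, and that
\begin{equation}\label{triang}
\Psi_n=\sum_{k\ge n}m_{nk}\Phi_k\quad(n\ge1),\qquad m_{11}=1,\qquad|m_{nk}|\le Ck^3.
\end{equation}
Let $1<R'<R$. Summing the series shows that for small $\eta$ we have $|\Psi_1|\ge|\Phi_1|/2$, and that $\Psi$ has property $(C'\eta,R')$.

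Each of the three transformations
$$F(0)\mapsto S(0)/g(0,0),\qquad S(0)\mapsto e^{B(t)}S(t),\qquad S(t)\mapsto g(0,t)F(t)$$
has the form \eqref{triang} with a universal $C$. For the first and the third this follows from \eqref{koebe2}. For the second it follows from \eqref{hk}, \eqref{duhamel} and $w'(0,0)=e^{-B(t)}$, since $P_k=0$ for $k\ge1$. By \eqref{near}, $F(0)$ has property $(\eta_0,R_0)$. Hence for a fixed $R\in(1,\min(R_0,2))$ and small $\eta_0$,
\begin{equation}\label{limacon}
\Big\|\frac{F(t)}{g(0,t)}-1-\alpha(t)\zeta\Big\|_R\le C\eta_0,\qquad|S_1(t)|\ge\tfrac12e^{-B(t)}|S_1(0)|>0.
\end{equation}
Here $\alpha(t):=F_1(t)/g(0,t)$ is bounded, by \eqref{koebe2}.

\subsubsection*{Step 2. Conclusion}
By \eqref{limacon} and Koebe's one-quarter theorem, the maps $f(t)/g(0,t)$ lie in a fixed set $\cK(R,M,1/4)$. As $\eta_0\to0$, their only possible limit points are the univalent polynomials $\zeta+\alpha\zeta^2$, that is, those with $|\alpha|\le1/2$. These polynomials are injective on $\overline\DD$, and $\chi=3$ at the cusp when $|\alpha|=1/2$. So they are admissible. By Lemma~\ref{lem:cusp} and compactness, if $\eta_0$ is small, all the maps $f(t)/g(0,t)$ lie in a fixed compact set of admissible maps.

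It follows that $g(0,t)^2$ is comparable to $S_0(t)=Q(T_e-t)$. So for $t\le T<T_e$, the maps $f(t)$ themselves stay in a compact set of admissible maps in some $\cK$. For $\gamma=0$, part~2 of Theorem~\ref{th:exist} now gives $T_0=T_e$. For $\gamma>0$, Proposition~\ref{prop:ubound} shows that the classical solution exists on $[0,T_e)$.

Finally $|S_1|\le S_0\to0$ as $t\to T_e$, so $B(t)\to\infty$ by \eqref{limacon}. Hence $\lambda^0\ne0$ on a set of positive measure in every interval $(T,T_e)$. By \eqref{balance}, at almost all of these times there is a cusp with $U>0$. \qed

\appendix

\section{Basic analysis preparations}\label{ineq}

The $k$-fold backward shift has norm at most $\sigma^{-k}$ on $X_\sigma$. Hence for $b,\tilde b$ holomorphic on $\DD$ and $\sigma>1$,
\begin{equation}\label{T1}
\nm{\cT_b\Phi}_\sigma\le|b|_\sigma\nm\Phi_\sigma,\qquad\cT_b\cT_{\tilde b}=\cT_{b\tilde b}.
\end{equation}
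By \eqref{VT}, $V_\xi$ is therefore bounded from $X_{\sigma'}$ to $X_\sigma$ for $\sigma'>\sigma$, and it is Lipschitz in $\xi$ in the operator norm.

\begin{lemma}
If $\Phi\in X_\sigma$ for some $\sigma>\rho$, then
\begin{equation}\label{dissip}
\Re\langle V_\xi\Phi,\Phi\rangle_\rho\le C(\rho)\nm\Phi_\rho^2.
\end{equation}
\end{lemma}

\begin{proof}
By Parseval's identity,
$$\Re\langle\cT_{I_\xi}L\Phi,\Phi\rangle_\rho=\int_\TT\Re I_\xi(\zeta/\rho)\,|L\Phi(\rho\zeta)|^2\,dm(\zeta)\ge0.$$
Now use \eqref{VT} and $|L\Phi(\xi)|\le C\nm\Phi_\rho$.
\end{proof}

Koebe's distortion theorem \cite[Ch.~1]{po} gives, for every map $f$ and $\zeta\in\DD$,
\begin{equation}\label{koebe}
\tfrac18(1-|\zeta|)\le|g(\zeta)|/g(0)\le2(1-|\zeta|)^{-3}.
\end{equation}
By Cauchy's estimate on $|\zeta|=k/(k+1)$,
\begin{equation}\label{koebe2}
|g_k|\le2e(k+1)^3g(0),\qquad|(1/g)_k|\le8e(k+1)/g(0).
\end{equation}

\begin{lemma}\label{lem:inv}
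Let $f\in\cK$, let $\sigma\in\{\rho,R\}$, and let $\Phi$ be holomorphic near $\overline\DD$ with $A_f\Phi\in X_\sigma$. Then
\begin{equation}\label{inv}
\nm\Phi_\sigma\le C(\cK)\big(\nm{A_f\Phi}_\sigma+|\Im\Phi_0|\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{A} and \eqref{T1},
\begin{equation}\label{param}
\Phi=\cT_{1/g}A_f\Phi-\cT_{1/g}\cT_{L\Phi}F.
\end{equation}
By \eqref{koebe2}, the last term has norm at most $C|L\Phi|_R$ in $X_R$. So $\Phi\in X_\sigma$. Since $|L\Phi|_R\le C\nm\Phi_\rho$, the case $\sigma=R$ follows from the case $\sigma=\rho$.

Suppose that \eqref{inv} fails for $\sigma=\rho$. Then there are $f^j\to f$ in $\cK$ and $\Phi^j$ with $\nm{\Phi^j}_\rho=1$, $A_{f^j}\Phi^j\to0$ and $\Im\Phi^j_0\to0$. By \eqref{param} and the compactness of $X_R\subset X_\rho$, a subsequence converges in $X_\rho$ to some $\Phi\ne0$. It satisfies $A_f\Phi=0$ and $\Im\Phi_0=0$.

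By \eqref{toeplitz}, $(A_f\Phi)_k=2\int\bar\zeta^k\Re(\bar g\,L\Phi)\,dA$. So the bounded function $\Re(\bar g\,L\Phi)$ is orthogonal to $\Re h$ for every polynomial $h$. By density the same holds for every holomorphic $h\in L^1(\DD)$. We may take $h=L\Phi/g$, because $g$ has only finitely many zeros on $\overline\DD$, all simple. This gives
$$\int_\DD|g|^2\big(\Re(L\Phi/g)\big)^2\,dA=0.$$
So $L\Phi/g$ is an imaginary constant. Its value $\Phi_0/g(0)$ at the origin is real. Hence $\Phi=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cusp}
1. If $f$ is a map and $g(a)=0$ with $a\in\TT$, then $\chi(a)\ge0$.

2. The admissible maps form an open subset of $\cK$.
\end{lemma}

\begin{proof}
Let $G(s):=f(ae^s)$, so that the disc corresponds to $\Re s<0$. Then $G'(0)=0$ and $G''(0)\ne0$, and $\nu:=G'''(0)/(6G''(0))$ has real part $\chi(a)/6$. For small $s$ and $h$,
\begin{equation}\label{mid}
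\frac{G(s+h)-G(s-h)}{2h}=G'(s)+\tfrac16G'''(s)h^2+O(h^4).
\end{equation}

1. By the implicit function theorem, \eqref{mid} vanishes at a point $s=-\nu h^2+O(h^4)$. If $\chi(a)<0$ and $h\neq0$ is small and imaginary, then $\Re(s\pm h)<0$. This contradicts univalence.

2. Let $f^j\to f$ in $\cK$ with $f$ admissible. The zeros of $g^j$ on $\TT$ accumulate only at zeros of $g$, so $f^j$ has no degenerate cusp for large $j$. Suppose that, along a subsequence, $f^j$ takes the same value at two distinct points of $\overline\DD$. Since $f$ is injective on $\overline\DD$, we may assume that both points converge to the same point $a$. Then $g(a)=0$, so $a\in\TT$.

Write the two points as $ae^{s_j\pm h_j}$ with $s_j,h_j\to0$. Let $ae^{p_j}$, $p_j\to0$, be the zero of $g^j$ near $a$; then $\Re p_j\ge0$. By \eqref{mid} for $f^j$,
$$s_j-p_j=-(\nu+o(1))h_j^2.$$
Since $\Re(s_j\pm h_j)\le0$, we have
$$|\Re h_j|\le-\Re s_j\le\Re(p_j-s_j)=O(|h_j|^2).$$
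So $h_j^2=-(1+o(1))|h_j|^2$, and $\Re(s_j-p_j)=(\Re\nu+o(1))|h_j|^2>0$. This contradicts $\Re s_j\le0\le\Re p_j$.
\end{proof}

\section{Identities}\label{iden}

The following two identities are checked on monomials:
\begin{align}
(\cT_b\Phi)_k&=\int_\DD\bar\zeta^k\,\bar b\,L\Phi\,dA,\label{toeplitz}\\
V_\xi\Phi&=-\cT_{I_\xi}L\Phi+L\Phi(\xi).\label{VT}
\end{align}
From the definition of $\cT_b$ we have $D\cT_b=\cT_bD-\cT_{Db}=\cT_bL-\cT_{Lb}$. Since $\cT_IS=\cT_{gI}F$, this gives
$$D\cT_IS=\cT_{gI}\,g-\cT_{L(gI)}F.$$
Let $W=\int V_\xi F\,d\lambda(\xi)$. By \eqref{VT} and \eqref{V},
$$W=-\cT_Ig+N_0\qquad\text{and}\qquad W=gI-N.$$
We use the first formula in $\cT_gW$ and the second in $\cT_{LW}F$. Adding the results gives
\begin{equation}\label{AW}
A_fW=-D\cT_IS+g(0)N_0-\cT_{LN}F.
\end{equation}

Now let $a$ be a simple zero of $g$ with $|a|<\rho$. The function
$$LV_\xi F(\zeta)=-\partial_\zeta\Big(\zeta(\xi+\zeta)\frac{g(\zeta)-g(\xi)}{\zeta-\xi}\Big)$$
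is holomorphic in both variables for $|\zeta|,|\xi|<R$. At $\zeta=\xi=a$ it equals $-3ag'(a)-a^2g''(a)$. Hence
\begin{equation}\label{near-id}
\ell_a(V_\xi F)=\chi(a)+O(|\xi-a|).
\end{equation}
For $\xi\in\TT$ at a fixed positive distance from $a$, we have instead $LV_\xi F(a)=ag'(a)I_\xi(a)-g(\xi)LI_\xi(a)$. Hence
\begin{equation}\label{far-id}
\ell_a(V_\xi F)=\frac{|a|^2-1}{|\xi-a|^2}+O(|g(\xi)|).
\end{equation}
The constants are uniform for the zeros $a_j$ in a chart.

\end{document}
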